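\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
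\newcommand{\cv}{\mathrm{cv}}
\newcommand{\lw}{{\textstyle\bigwedge}}
\newcommand{\ind}[1]{\langle #1 \rangle}
\newcommand{\uPerm}{\underline{\mathrm{Perm}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{The Laguerre category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Snowden and Snyder characterized the Delannoy category by the action of the second Adams operation on a generator. We show that a weakening of their condition admits exactly one more category, and that this category is of a new kind. Theorem~A constructs it: it is a semi-simple pre-Tannakian category, defined over every field, whose simple objects multiply like the Laguerre polynomials. Theorem~B states that it has no non-trivial \'etale algebras, has zero Lie algebra, and is not an interpolation category. Theorem~C is the characterization. Theorem~D answers a question of Snowden and Snyder in characteristic~0: the Adams operations are trivial for every regular measure on an oligomorphic group that preserves a total order.
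\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Snowden and Snyder \cite{SS} proved that the Delannoy category $\cD$ is the only semi-simple pre-Tannakian category with a generator that is fixed by the second Adams operation and has simple exterior powers. Results like this serve a larger goal, which is to learn what pre-Tannakian categories exist. In this paper we find a new one, next to $\cD$, that comes neither from an oligomorphic group nor from interpolation. We also answer one of the two questions posed in \cite{SS}.

\subsection{Background}

In characteristic~0, pre-Tannakian categories of moderate growth come from supergroups \cite{De2}. The examples of faster growth in the literature have two sources. One is interpolation, which builds categories such as Deligne's $\mathrm{Rep}(\mathbf{GL}_t)$ from families of groups \cite{De3}. The other is the construction of Harman and Snowden \cite{HS1}, which starts from an oligomorphic group with a measure. The Delannoy category \cite{HSS} arises in the second way.

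Harman and Snowden have proposed the working hypothesis that every pre-Tannakian category in characteristic~0 comes from an ``algebraic-oligomorphic'' group \cite[\S 1.1]{HS2}. In this picture, \'etale algebras detect the component group, and the categories with trivial identity component are the \emph{discrete} ones, those generated by \'etale algebras. One would thus expect a category with no Lie algebra and no \'etale algebras to be essentially trivial.

\subsection{The Laguerre category}

Let $\mathsf{L}_n(z)$ be the $n$th Laguerre polynomial, and let $D_n$ be the number of derangements of $n$ letters. The following is our main result.

\begin{maintheorem} \label{thm:A}
Over any field $k$ there is a semi-simple pre-Tannakian category $\cL$, with a generator $Y$, that has the following properties.
\begin{enumerate}[(a)]
\item The simple objects are the exterior powers $L_n=\lw^n Y$, for $n \ge 0$. They are pairwise non-isomorphic and self-dual, with $\End(L_n)=k$ and $\dim L_n=(-1)^n$.
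\item We have $Y \otimes L_n \cong L_{n+1}^{\oplus (n+1)} \oplus L_n^{\oplus 2n} \oplus L_{n-1}^{\oplus n}$.
\item Put $z=[Y]+1$. Then $\rK(\cL) \otimes \bQ=\bQ[z]$ and $[L_n]=(-1)^n \mathsf{L}_n(z)$. For every object $M$ we have
\[
\dim \Hom(\bone, M) = \int_0^{\infty} [M] \, e^{-z} \, dz.
\]
In particular, $\dim \Hom(\bone, Y^{\otimes n})=D_n$.
\item In characteristic~$0$, the Adams operations are given by $\psi^n(z)=nz$.
\end{enumerate}
\end{maintheorem}

We call $\cL$ the \emph{Laguerre category}. Its morphisms are linear combinations of matroid polytopes, composed by integrating against the Euler characteristic. It has super-exponential growth, although its simple objects are indexed by $\bN$, like those of $\mathbf{SL}_2$. The next theorem separates it from both known sources.

\begin{maintheorem} \label{thm:B}
Suppose $k$ is algebraically closed of characteristic $\ne 2$.
\begin{enumerate}[(a)]
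\item Every \'etale algebra in $\cL$ is a product of copies of $\bone$.
\item The Lie algebra of Deligne's fundamental group of $\cL$ is zero.
\item Every non-trivial simple object generates $\cL$.
\item There is no tensor functor from $\cL$ to an ultraproduct of categories of finite dimensional super vector spaces.
\end{enumerate}
\end{maintheorem}

By (a), $\cL$ is not the category attached to any oligomorphic group, and by (d) it does not interpolate representations of groups or supergroups. By (a) and (b), its fundamental group is ``connected'' and has no Lie algebra, and yet it has infinitely many irreducible representations. We know of no example in the literature, in characteristic~0, that satisfies (a) and (b), apart from vector spaces and super vector spaces. The hypothesis of \cite{HS2} is not a formal conjecture, so we do not claim to disprove it. However, any precise form of it must allow non-trivial connected groups with zero Lie algebra.

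\subsection{Characterization by Adams operations}

The Delannoy and Laguerre categories are the two solutions of a single problem.

\begin{maintheorem} \label{thm:C}
Suppose $k$ is algebraically closed of characteristic~$0$. Let $\cC$ be a semi-simple pre-Tannakian category with a non-invertible generator $X$ such that:
\begin{enumerate}[(i)]
\item $\psi^2[X]=a[X]+b$ for some integers $a$ and $b$.
\item Every exterior power of $X$ is simple.
\end{enumerate}
Then either $(a,b)=(1,0)$ and $\cC$ is equivalent to $\cD$, or $(a,b)=(2,1)$ and there is a tensor equivalence $\cL \to \cC$ taking $Y$ to $X$.
\end{maintheorem}

The statement that $(a,b)=(1,0)$ implies $\cC \simeq \cD$ is \cite[Theorem~A]{SS}, which we use.

\subsection{Categories with trivial Adams operations}

Question~1.3 of \cite{SS} asks if the Adams operations are trivial for every semi-simple category coming from an ordered oligomorphic group with a regular measure. In characteristic~0 the answer is yes, and semi-simplicity need not be assumed.

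\begin{maintheorem} \label{thm:D}
Suppose $k$ has characteristic~$0$. Let $(G,\Omega)$ be an oligomorphic group with a regular measure $\mu$, and let $\cC$ be the Karoubi envelope of $\uPerm(G,\mu)$. Consider the conditions:
\begin{enumerate}[(a)]
\item $G$ preserves a total order on $\Omega$.
\item $\mu(X)=\pm 1$ for every transitive $G$-set $X$.
\item $\mu$ is $\bZ$-valued, $\cC$ is semi-simple, and all Adams operations on $\rK(\cC)$ are trivial.
\end{enumerate}
Then {\rm (a)} implies {\rm (b)}, and {\rm (b)} is equivalent to {\rm (c)}. If {\rm (b)} holds then every simple object of $\cC$ has dimension $\pm 1$.
\end{maintheorem}

This applies to the wreath product of $\Aut(\bR,<)$ with itself, a case left open in \cite{SS}. We do not settle Question~1.2 of \cite{SS}, which asks if every semi-simple category with trivial Adams operations comes from an ordered oligomorphic group. In particular, we do not know if (b) implies (a). Theorem~\ref{thm:B} does rule out one natural approach to that question: vanishing of the Lie algebra does not imply discreteness.

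\subsection{Relation to other work}

Composing kernels by Euler integration is how the Delannoy category is defined \cite{HSS}, and linearized categories of relations go back to Knop \cite{Knop}. Schrijver \cite{Sch} composed matroids as relations, and Purbhoo \cite{Pur} built (non-linear) rigid monoidal categories from them. Derksen and Fink \cite{DF} determined the span of the indicator functions of matroid polytopes. Our Lemma~\ref{lem:DF} is a form of their identity, and our reduced chain functions are Schubert matroids without loops or coloops. Eur, Huh and Larson \cite{EHL} found a perfect pairing on that span, which is closely related to the trace pairing of $\cL$. We do not use these results. Even and Gillis \cite{EG} interpreted integrals of products of Laguerre polynomials as derangement numbers, and Theorem~\ref{thm:A} categorifies their formula.

The proof of Theorem~\ref{thm:C} follows the pattern of \cite{SS} and \cite{MPS}. In Theorem~\ref{thm:D}, the implication from (a) to (b) is essentially the computation of the dimensions of ordered \'etale algebras in \cite{CHS}, and the use of traces modulo $p$ comes from \cite{HS1}.

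\subsection{Outline of proofs}

The object $Y$ is the open interval $(0,1)$. In \S \ref{s:const} we show that morphisms are spanned by functions attached to ordered set partitions with no singleton blocks. In \S \ref{s:simple} we deduce that almost all of these are killed by antisymmetrization, which makes the exterior powers simple. We also write the identity of $Y^{\otimes n}$, up to smaller tensor powers, as a sum of $n!$ idempotents indexed by total orders. This gives Theorem~\ref{thm:A}.

Theorem~\ref{thm:B} is proved in \S \ref{s:group}. Its main point is that the character of an \'etale algebra takes values in $\bN$, while $z$ varies continuously. For Theorem~\ref{thm:C} (\S \ref{s:char}), we extract two trivalent vertices from the hypotheses and show that their relations evaluate all closed graphs. For Theorem~\ref{thm:D} (\S \ref{s:order}), we show that the category is semi-simple modulo every prime, and hence split over $\bZ$ by Minkowski's theorem.

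\subsection{Terminology and notation}

We use the conventions of \cite[\S 1.5]{SS}. Tensor categories and tensor functors are $k$-linear and symmetric. A \emph{pre-Tannakian} category is a rigid abelian tensor category with objects of finite length, finite dimensional $\Hom$ spaces, and $\End(\bone)=k$. We put $\Gamma=\Hom(\bone,-)$. In any characteristic, $\lw^n X$ is the image of the antisymmetrizer on $X^{\otimes n}$. For a statement $P$, we let $\ind{P}$ be $1$ if $P$ is true and $0$ otherwise.

\section{The construction} \label{s:const}

In this section we define $\cL$. Until we extend scalars, everything takes place over $\bZ$.

\subsection{Euler integration}

A function $\bR^n \to \bZ$ is \emph{constructible} if it is an integer combination of indicator functions of bounded, relatively open, convex polyhedra. There is an additive functional $\int$ on such functions that gives a relatively open polyhedron of dimension $d$ the value $(-1)^d$. It is invariant under affine isomorphisms and satisfies Fubini's theorem \cite[Ch.~4]{vdD}. Thus a point has integral $1$, an open interval has integral $-1$, and a half-open interval has integral $0$.

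\subsection{Chain functions}

Put $I=(0,1)$. For a finite set $E$, a point $x \in \bR^E$, and a subset $S \subset E$, put $x(S)=\sum_{i \in S} x_i$.

\begin{definition}
A \emph{chain function} on $E$ is a function $I^E \to \bZ$ of the form
\begin{equation} \label{eq:chain}
\theta(x) = \ind{x(E)=d} \prod_{S \in F} \ind{x(S) \le r_S},
\end{equation}
where $F$ is a chain of subsets of $E$, and $d$ and the $r_S$ are integers. We let $V(E)$ be the $\bZ$-span of the chain functions.
\end{definition}

There are finitely many chain functions on $E$, so $V(E)$ is free of finite rank. We have $V(\varnothing)=\bZ$.

Let $r \colon 2^E \to \bZ \cup \{\infty\}$ be \emph{submodular}, meaning that $r(S \cup T)+r(S \cap T) \le r(S)+r(T)$ for all $S$ and $T$, and suppose $r(\varnothing)=0$ and $r(E)<\infty$. Put
\[
P(r) = \{ x \in \bR^E \mid \text{$x(E)=r(E)$, and $x(S) \le r(S)$ for all $S$} \}.
\]
When $r$ is the rank function of a matroid, this is its base polytope.

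\begin{lemma} \label{lem:DF}
For all $x \in \bR^E$ we have
\[
\ind{x \in P(r)} = \ind{x(E)=r(E)} \sum_F (-1)^{|F|} \prod_{S \in F} \ind{x(S)>r(S)},
\]
where $F$ runs over the chains of non-empty proper subsets of $E$, including the empty chain. In particular, the indicator function of $P(r) \cap I^E$ belongs to $V(E)$.
\end{lemma}

\begin{proof}
Fix $x$ with $x(E)=r(E)$. The function $g(S)=r(S)-x(S)$ is submodular and vanishes on $\varnothing$ and $E$. Let $N$ be the poset of sets $S$ with $g(S)<0$. The sum in the statement is $1-\chi(N)$, where $\chi(N)$ is the Euler characteristic of the order complex. If $x \in P(r)$ then $N$ is empty and the sum is $1$. Otherwise, let $T$ minimize $g$. For $S \in N$ we have
\[
g(S \cup T) \le g(S)+g(T)-g(S \cap T) \le g(S)<0.
\]
The inclusions $S \subset S \cup T \supset T$ therefore contract $N$, and the sum is $0$. For the last claim, substitute $\ind{x(S)>r(S)}=1-\ind{x(S) \le r(S)}$ and expand.
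\end{proof}

\begin{proposition} \label{prop:closed}
The groups $V(E)$ are closed under the following operations.
\begin{enumerate}[(a)]
\item If $f \in V(E)$ and $f' \in V(E')$ then $(x,x') \mapsto f(x)f'(x')$ belongs to $V(E \sqcup E')$.
\item If $f \in V(E \sqcup \{i,j\})$ then the \emph{contraction} $x \mapsto \int_I f(x,y,1-y)\,dy$ belongs to $V(E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) In a non-zero chain function we may assume that $F$ consists of non-empty proper subsets. The function is then the indicator of $P(r) \cap I^E$, where $r(S)=r_S$ for $S \in F$, $r(\varnothing)=0$, $r(E)=d$, and $r=\infty$ elsewhere. This $r$ is submodular, since any two sets on which it is finite are nested. Given two such functions $r$ and $r'$, we have $P(r) \times P(r')=P(r'')$ for the submodular function $r''(S \sqcup S')=r(S)+r'(S')$. Now apply Lemma~\ref{lem:DF}.

(b) Let $f$ be a chain function. Since $F$ is a chain, after possibly exchanging $i$ and $j$ we may assume that every member of $F$ containing $j$ also contains $i$. Put $x_i=y$ and $x_j=1-y$. Each condition in \eqref{eq:chain} is then either independent of $y$ or an upper bound on $y$. The integral of $I \cap (-\infty,c]$ is $-\ind{c \ge 1}$. The contraction is therefore $-1$ times the result of substituting $x_i=1$ and $x_j=0$ in \eqref{eq:chain}, and that result is a chain function on $E$.
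\end{proof}

A non-zero chain function can be written as
\[
\theta(x)=\ind{x(E)=r_{\ell}} \prod_{s=1}^{\ell-1} \ind{x(S_s) \le r_s}, \qquad \varnothing=S_0 \subsetneq S_1 \subsetneq \cdots \subsetneq S_{\ell}=E.
\]
Put $r_0=0$. We call the sets $B_s=S_s \setminus S_{s-1}$ the \emph{blocks}. We say that the expression is \emph{reduced} if $0<r_s-r_{s-1}<|B_s|$ for all $s$. In that case every block has at least two elements.

\begin{proposition} \label{prop:reduced}
Every non-zero chain function has a reduced expression.
\end{proposition}

\begin{proof}
Choose an expression with $\ell$ minimal. On $I^E$ we have $0<x(B_s)<|B_s|$. If $r_s-r_{s-1} \le 0$ then $x(S_s) \le r_s$ implies $x(S_{s-1})<r_{s-1}$. For $s=1$ this forces $\theta=0$, and for $s>1$ it makes the condition on $S_{s-1}$ redundant. If $r_s-r_{s-1} \ge |B_s|$ then $x(S_{s-1}) \le r_{s-1}$ implies $x(S_s)<r_s$. For $s=\ell$ this forces $\theta=0$, and for $s<\ell$ it makes the condition on $S_s$ redundant.
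\end{proof}

\subsection{The category}

Define a category $\cL_{\bZ}$ with one object $Y^{\otimes E}$ for each finite set $E$. A morphism $Y^{\otimes E} \to Y^{\otimes E'}$ is a function $f(x',x)$ on $I^{E'} \times I^E$ such that $(x',y) \mapsto f(x',1-y)$ belongs to $V(E' \sqcup E)$. Here $1-y$ has coordinates $1-y_i$. We call the coordinates of $x$ \emph{inputs} and those of $x'$ \emph{outputs}. Composition is given by
\[
(gf)(x'',x)=\int g(x'',x') f(x',x) \, dx'.
\]
This is a product followed by a sequence of contractions, so it is a morphism by Proposition~\ref{prop:closed}. It is associative by Fubini's theorem, and $\ind{x'=x}$ is the identity.

Disjoint union of sets and product of functions make $\cL_{\bZ}$ symmetric monoidal, with the symmetry permuting coordinates. The function $\ind{x_1+x_2=1}$ defines morphisms $\ev \colon Y^{\otimes 2} \to \bone$ and $\cv \colon \bone \to Y^{\otimes 2}$, which form a symmetric self-duality of $Y$. We have $\dim Y=\int_I 1=-1$.

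\begin{definition}
The \emph{Laguerre category} $\cL$ over $k$ is obtained from $\cL_{\bZ}$ by tensoring the $\Hom$ groups with $k$, and then adjoining finite direct sums and images of idempotents.
\end{definition}

It is a rigid tensor category with finite dimensional $\Hom$ spaces and $\End(\bone)=k$.

\subsection{Morphisms on two strands}

Write $u=x'-x$. For distinct $i,j \in E$, define endomorphisms of $Y^{\otimes E}$ by
\[
\beta_{ij}(x',x)=\ind{u_i+u_j=0} \prod_{l \ne i,j} \ind{u_l=0}, \qquad
\gamma_{ij}(x',x)=\beta_{ij}(x',x) \, \ind{u_i \le 0}.
\]
Thus $\gamma_{ij}$ moves a non-negative amount from coordinate $i$ to coordinate $j$. We have
\begin{equation} \label{eq:gamma}
\gamma_{ij}+\gamma_{ji}=\id+\beta_{ij}.
\end{equation}
For $s=0,1$, the function $\ind{x_1+x_2=y+s}$ defines morphisms $\mu_s \colon Y^{\otimes 2} \to Y$ and $\delta_s \colon Y \to Y^{\otimes 2}$. Separating the cases where $x_1+x_2$ is less than, equal to, or greater than $1$, we find
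\begin{equation} \label{eq:beta}
\beta_{12}=\delta_0 \mu_0+\cv \circ \ev+\delta_1 \mu_1.
\end{equation}
We say that a morphism $f$ \emph{merges} the outputs $i$ and $j$ if it depends on $x'_i$ and $x'_j$ only through their sum. In this case $\beta_{ij}f=-f$, because the integral defining $\beta_{ij}f$ is that of a constant over an open interval.

\begin{proposition} \label{prop:gen}
The group $\Gamma(Y^{\otimes n})$ is spanned by tensors built from $\delta_0$, $\delta_1$, $\cv$, and the symmetry.
\end{proposition}

\begin{proof}
For $n>0$, a reduced chain function $\theta$ merges two outputs, so $\theta=-\beta_{ij}\theta$ for some $i$ and $j$. Apply \eqref{eq:beta} and use induction on $n$.
\end{proof}

\section{Simple objects} \label{s:simple}

In this section we prove Theorem~\ref{thm:A}.

\subsection{Decomposing the identity}

Fix $n \ge 1$ and let $E=\{1,\ldots,n\}$. Let $\cI_n$ be the ideal of $\cL_{\bZ}$ generated by the identities of the objects $Y^{\otimes m}$ with $m<n$. We write $\equiv$ for congruence modulo $\cI_n$. By \eqref{eq:beta}, we have $\beta_{ij} \equiv 0$ on $Y^{\otimes n}$. Hence $f \equiv 0$ for any endomorphism $f$ of $Y^{\otimes n}$ that merges two outputs.

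For a chain $F$ of non-empty proper subsets of $E$, put
\[
\gamma_F(x',x)=\ind{u(E)=0} \prod_{S \in F} \ind{u(S) \le 0}, \qquad u=x'-x.
\]
This is an endomorphism of $Y^{\otimes n}$, and it merges two outputs unless $F$ is maximal. A maximal chain consists of the initial segments of a total order $\prec$ on $E$, and we then write $\gamma_{\prec}$. We write $\gamma$ when $\prec$ is the standard order. The $\gamma_{\prec}$ are the conjugates $w \gamma w^{-1}$, for $w \in \fS_n$.

\begin{lemma} \label{lem:sum}
The endomorphism $\id-\sum_{\prec} \gamma_{\prec}$ is an integer combination of morphisms that merge two outputs.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:DF} at the point $u$, with $r=0$, so that $P(r)=\{0\}$. We obtain
\[
\ind{u=0}=\ind{u(E)=0} \sum_F \prod_{S \in F} \big( \ind{u(S) \le 0}-1 \big).
\]
On expanding the products, each $\gamma_F$ with $F$ maximal appears with coefficient $1$.
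\end{proof}

\begin{lemma} \label{lem:orth}
If $\prec$ and $\prec'$ are distinct total orders then $\gamma_{\prec'} \gamma_{\prec} \equiv 0$.
\end{lemma}

\begin{proof}
Choose $i$ and $j$ with $i \prec j$ and $j \prec' i$. Let $v \in \bR^E$ have $v_i=-1$, $v_j=1$, and all other coordinates zero. Then $v(S) \le 0$ for each initial segment $S$ of $\prec$, and $v(S) \ge 0$ for each initial segment of $\prec'$.

The value $(\gamma_{ji} \gamma_{\prec})(x'',x)$ is the integral of the set of $t \ge 0$ such that $x'=x''+tv$ lies in $I^E$ and $\gamma_{\prec}(x',x)=1$. The first condition restricts $t$ to an interval $[0,t_0)$. The second is a closed condition on $t$, and it is preserved when $t$ increases. The set is thus empty or a half-open interval, and so $\gamma_{ji}\gamma_{\prec}=0$. The same argument, with $x'=x+tv$ and the condition $\gamma_{\prec'}(x'',x')=1$, gives $\gamma_{\prec'}\gamma_{ij}=0$. By \eqref{eq:gamma},
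\[
\gamma_{\prec'}\gamma_{\prec}=\gamma_{\prec'}(\gamma_{ij}+\gamma_{ji}-\beta_{ij})\gamma_{\prec}=-\gamma_{\prec'}\beta_{ij}\gamma_{\prec} \equiv 0. \qedhere
\]
\end{proof}

By these two lemmas, the $\gamma_{\prec}$ are orthogonal idempotents modulo $\cI_n$, with sum the identity.

\subsection{Exterior powers}

Let $\alpha_n=\sum_{w \in \fS_n} \sgn(w) w$, acting on $Y^{\otimes n}$.

\begin{lemma} \label{lem:alt}
We have $\alpha_n \gamma \alpha_n=\alpha_n$. For any morphism $f \colon Y^{\otimes m} \to Y^{\otimes n}$ in $\cL_{\bZ}$, the morphism $\alpha_n f \alpha_m$ is zero if $m \ne n$, and is an integer multiple of $\alpha_n$ if $m=n$.
\end{lemma}

\begin{proof}
The $\Hom$ groups are torsion-free, so $\alpha_n f=0$ whenever $f$ is fixed by a transposition of outputs, and likewise for inputs. Multiplying Lemma~\ref{lem:sum} by $\alpha_n$ on both sides therefore gives $n! \, \alpha_n=n! \, \alpha_n \gamma \alpha_n$. This proves the first claim.

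For the second, we may assume that $f$ is given by a reduced chain function. If some block contains two inputs or two outputs then $\alpha_n f \alpha_m=0$. Otherwise every block consists of one input and one output. Then $m=n$, each $r_s-r_{s-1}$ equals $1$, and so $f=w \gamma w'$ for some permutations $w$ and $w'$. Thus $\alpha_n f \alpha_n=\pm \alpha_n$.
\end{proof}

By the lemma, $e_n=\gamma \alpha_n$ is an idempotent of $\cL_{\bZ}$. Let $L_n$ be its image in $\cL$. We put $e_0=\id_{\bone}$ and $L_0=\bone$.

\begin{proposition} \label{prop:ss}
The category $\cL$ is semi-simple pre-Tannakian. The $L_n$ are its simple objects, they are pairwise non-isomorphic, and $\End(L_n)=k$. We have $L_n \cong \lw^n Y$ and $\dim L_n=(-1)^n$. The object $Y^{\otimes n}$ is the direct sum of $n!$ copies of $L_n$ and copies of the $L_m$ with $m<n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:alt}, $e_n f e_m=\gamma \alpha_n (f\gamma) \alpha_m$ is zero for $m \ne n$ and a multiple of $e_n$ for $m=n$. The trace of $e_n$ is an integer, so it can be computed over $\bQ$. There it equals
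\[
\tr(\gamma \alpha_n)=\tfrac{1}{n!}\tr(\alpha_n \gamma \alpha_n)=\tfrac{1}{n!}\tr(\alpha_n)=\binom{-1}{n}=(-1)^n.
\]
Thus $L_n \ne 0$ over every field. We conclude that $\Hom(L_m,L_n)$ is $k$ if $m=n$ and zero otherwise.

By Lemma~\ref{lem:orth}, we have $\gamma w \gamma \equiv 0$ for $w \ne 1$. Hence $e_n \gamma \equiv \gamma^2 \equiv \gamma$, and also $\gamma e_n \equiv e_n$. Modulo $\cI_n$, the idempotents $\gamma$ and $e_n$ therefore have isomorphic images, and so $Y^{\otimes n}$ becomes isomorphic to $L_n^{\oplus n!}$. By induction on $n$, the identity of $Y^{\otimes n}$ is a sum of morphisms that factor through the $L_m$ with $m \le n$. So $Y^{\otimes n}$ is a summand of a direct sum of these objects.

It follows that every object of $\cL$ is a direct sum of $L_m$'s, and that $\cL$ is semi-simple abelian. Passing to the quotient by $\cI_n$ kills exactly $L_0,\ldots,L_{n-1}$, which gives the multiplicity $n!$. Finally, $e_n=\gamma\alpha_n$ and $\alpha_n=\alpha_n e_n$ have the same kernel, so their images are isomorphic.
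\end{proof}

\subsection{Fusion rules}

We state the next lemma abstractly, since it is needed again in \S \ref{s:char}.

\begin{lemma} \label{lem:fusion}
Let $X$ be a self-dual object of dimension $-1$ in a semi-simple pre-Tannakian category of characteristic~$0$. Suppose that the $X_n=\lw^n X$ are pairwise non-isomorphic with $\End(X_n)=k$, and that $X^{\otimes n}$ is the sum of $X_n^{\oplus n!}$ and copies of the $X_m$ with $m<n$. Then
\[
X \otimes X_n \cong X_{n+1}^{\oplus(n+1)} \oplus X_n^{\oplus 2n} \oplus X_{n-1}^{\oplus n}.
\]
\end{lemma}

\begin{proof}
Let $c(n,m)$ be the multiplicity of $X_m$ in $X \otimes X_n$. It vanishes for $m>n+1$. It is symmetric in $n$ and $m$ since $X$ is self-dual, so it also vanishes for $m<n-1$. Counting copies of $X_{n+1}$ in $X \otimes X^{\otimes n}$ gives $c(n,n+1)=n+1$, and hence $c(n,n-1)=n$. Since $\dim X_m=(-1)^m$, taking dimensions gives $-1=-(n+1)+c(n,n)-n$.
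\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The groups $\Hom(L_m, Y \otimes L_n)$ and $\Gamma(L_n \otimes L_n)$ are obtained by extending scalars from direct summands of free abelian groups, so their dimensions do not depend on $k$. We may thus verify self-duality and (b) in characteristic~0. There the first is clear and the second is Lemma~\ref{lem:fusion}. Proposition~\ref{prop:ss} gives the rest of (a).

The Laguerre polynomials are orthonormal for the measure $e^{-z}dz$ on $[0,\infty)$, and they satisfy
\[
(n+1)\mathsf{L}_{n+1}=(2n+1-z)\mathsf{L}_n-n\mathsf{L}_{n-1}, \qquad
\sum_{n \ge 0} \mathsf{L}_n(z) t^n=\frac{e^{-zt/(1-t)}}{1-t};
\]
see \cite[\S 5.1]{Sz}. By (b), the classes $(-1)^n[L_n]$ obey this recurrence, with the same initial value. So $[L_n]=(-1)^n\mathsf{L}_n(z)$. The integral formula in (c) holds for $M=L_n$ by orthogonality to $\mathsf{L}_0=1$, and hence for all $M$. For $M=Y^{\otimes n}$ it gives $\sum_m (-1)^{n-m}\binom{n}{m} m!=D_n$.

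Finally, in characteristic~0 we have
\[
\sum_{n \ge 1} (-1)^{n-1} \psi^n[Y] \frac{t^n}{n}=\log \sum_{n \ge 0} [L_n] t^n=\frac{zt}{1+t}-\log(1+t).
\]
Thus $\psi^n[Y]=nz-1$, which is (d).
\end{proof}

\begin{remark}
By (c) and \cite{EG}, the dimension of $\Gamma(L_{n_1} \otimes \cdots \otimes L_{n_r})$ is the number of rearrangements of the word $1^{n_1} \cdots r^{n_r}$ in which no position keeps its letter. Also, the reduced expressions have exponential generating function $(1-\sum_{m \ge 2}(m-1)t^m/m!)^{-1}=e^{-t}/(1-t)$. There are thus $D_n$ of them on $n$ letters, and they form a basis of $\Gamma(Y^{\otimes n})$.
\end{remark}

\section{The fundamental group} \label{s:group}

In this section we prove Theorem~\ref{thm:B}. We assume that $k$ is algebraically closed of characteristic $\ne 2$.

\subsection{\'Etale algebras}

An \emph{\'etale algebra} is a commutative algebra whose trace pairing is perfect. We use two general facts. First, the multiplication of an \'etale algebra has a bimodule splitting \cite[\S 3.1]{CHS}. Second, the \'etale algebras in a pre-Tannakian category are anti-equivalent to the finitary $G$-sets for some group $G$, with $\oplus$ and $\otimes$ corresponding to disjoint union and product \cite[Theorem~6.1]{HS2}.

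\begin{lemma} \label{lem:pos}
If $A$ is an \'etale algebra in $\cL$ then the polynomial $P=[A]$ is non-negative on $[0,\infty)$.
\end{lemma}

\begin{proof}
Free $A$-modules are projective since $\cL$ is semi-simple, and by the first fact every $A$-module is a summand of a free one. The category of $A$-modules is therefore semi-simple. For objects $M$ and $N$ of $\cL$, Theorem~\ref{thm:A}(c) gives
\[
\dim \Hom_A(A \otimes M, A \otimes N)=\dim \Hom(M, A \otimes N)=\int_0^{\infty} P \, [M] \, [N] \, e^{-z} \, dz.
\]
The left side defines a positive semi-definite form on $\rK(\cL)$. Thus $\int_0^{\infty} PQ^2 e^{-z}dz \ge 0$ for every real polynomial $Q$. The measure $|P|e^{-z}dz$ has a finite exponential moment, so polynomials are dense in its $L^2$ space. We may therefore take $Q$ to be the indicator function of the set where $P<0$, and this set must be empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(a)]
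Let $A$ be an \'etale algebra with class $P$, and let $U$ be the corresponding $G$-set. Let $A^{[n]}$ be the \'etale algebra corresponding to the set $U^{[n]}$ of $n$-tuples with distinct entries. The product $U^{[n]} \times U$ is the disjoint union of $U^{[n+1]}$ and $n$ copies of $U^{[n]}$. Hence $A^{[n]}$ has class $P(P-1)\cdots(P-n+1)$. By Lemma~\ref{lem:pos}, this is non-negative on $[0,\infty)$ for every $n$. It follows that $P$ maps $[0,\infty)$ into $\bN$, so $P$ is constant. Thus $A$ is a trivial object. It is then an ordinary \'etale $k$-algebra, and so a product of copies of $k$.
\end{proof}

\subsection{The Lie algebra}

The fundamental group of $\cL$ represents the tensor automorphisms of the functors $X \mapsto R \otimes X$, for commutative algebras $R$ \cite[\S 8]{De1}. Take $R=\bone \oplus M^*$ with $M^*$ of square zero. We see that a map from $M$ to the Lie algebra is a \emph{derivation}: a family of maps $\partial_X \colon M \otimes X \to X$, natural in $X$, such that $\partial_{X \otimes X'}=\partial_X \otimes \id+\id \otimes \partial_{X'}$. Note that $\partial_{\bone}=0$, so a derivation kills every invariant tensor.

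\begin{proof}[Proof of Theorem~\ref{thm:B}(b)]
Suppose $\partial$ is a non-zero derivation. We may assume $M$ is simple. Since $Y$ generates, $\partial_Y \ne 0$. Regard $\partial_Y$ as a map $M \to Y \otimes Y$. Its image is antisymmetric, because $\partial$ kills $\cv$. Since $\lw^2 Y$ is simple, $\partial_Y$ identifies $M$ with $\lw^2 Y$. Composing with $\alpha_2 \colon Y^{\otimes 2} \to \lw^2 Y$, we obtain a derivation with parameter object $Y^{\otimes 2}$ that acts on $Y$ by the kernel
\[
\ind{x'=y_1}\ind{x+y_2=1}-\ind{x'=y_2}\ind{x+y_1=1}.
\]
This derivation must kill the invariant $\ind{x_1+x_2+x_3=1}$. But applying it gives
\[
\sum_{i=1}^3 \Big( \ind{x_i=y_1}\ind{x_j+x_l=y_2}-\ind{x_i=y_2}\ind{x_j+x_l=y_1} \Big),
\]
where $\{i,j,l\}=\{1,2,3\}$. This function takes the value $1$ at $x=(\tfrac{1}{10},\tfrac{2}{10},\tfrac{3}{10})$ and $y=(\tfrac{1}{10},\tfrac{5}{10})$, a contradiction.
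\end{proof}

\subsection{Subcategories and functors}

\begin{proof}[Proof of Theorem~\ref{thm:B}(c,d)]
By Theorem~\ref{thm:A}(b) and self-duality, $Y$ has multiplicity $2n$ in $L_n \otimes L_n$. This gives (c). Theorem~\ref{thm:A} also gives
\[
\Sym^2 Y \cong \lw^2 Y \oplus Y^{\oplus 2} \oplus \bone.
\]
A functor as in (d) would produce a finite dimensional super vector space $W$, over a field of characteristic $\ne 2$, that satisfies the same relation. Let $N$ be the total (even plus odd) dimension of $W$. The total dimensions of $\Sym^2 W$ and $\lw^2 W$ differ by at most $N$, so they cannot differ by $2N+1$.
\end{proof}

\section{The characterization} \label{s:char}

In this section we prove Theorem~\ref{thm:C}. Let $k$, $\cC$, and $X$ be as in that theorem, and put $d=\dim X$.

\subsection{A dichotomy}

\begin{lemma}
The objects $\bone$, $X$, and $\lw^2 X$ are pairwise non-isomorphic, and $(a,b)$ is $(1,0)$ or $(2,1)$.
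\end{lemma}

\begin{proof}
Simple objects of $\cC$ have non-zero dimension. So $\binom{d}{n} \ne 0$ for all $n$, that is, $d \notin \bN$. This excludes $X \cong \bone$. It also excludes $X \cong \lw^2 X$, which would force $d=3$.

Suppose $\lw^2 X \cong \bone$. Then $d=-1$ and $[\Sym^2 X]=a[X]+b+1$. The unit occurs at most once in $X^{\otimes 2}$, so $b+1=0$. Taking dimensions gives $a=0$. Then $X^{\otimes 2} \cong \bone$, contradicting the assumption that $X$ is not invertible.

The three simples are thus distinct, and
\[
\Sym^2 X \cong \lw^2 X \oplus X^{\oplus a} \oplus \bone^{\oplus b}
\]
with $a \ge 0$ and $b \in \{0,1\}$. Taking dimensions gives $d=ad+b$. If $b=0$ then $a=1$.

Suppose $b=1$, so that $X$ is self-dual. Write $x=[X]$, and let $\epsilon \colon \rK(\cC) \to \bZ$ be the multiplicity of $\bone$. Then $\epsilon(x)=0$, $\epsilon(x^2)=1$, $\epsilon(x^3)=a$, and $\epsilon(x^4)=a^2+5$. The traces on $\Gamma(X^{\otimes 4})$ of a transposition, a double transposition, and a 4-cycle are
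\[
\epsilon(x^2 \psi^2 x)=a^2+1, \qquad \epsilon((\psi^2 x)^2)=a^2+1, \qquad \epsilon(\psi^2\psi^2 x)=a+1.
\]
The irreducible character of $\fS_4$ indexed by $(2,1,1)$ has degree $3$, takes the values $-1$, $-1$, $1$ on these classes, and vanishes on 3-cycles. Its multiplicity in $\Gamma(X^{\otimes 4})$ is therefore
\[
\frac{3(a^2+5)-6(a^2+1)-3(a^2+1)+6(a+1)}{24}=\frac{(2-a)(1+a)}{4}.
\]
For $a \ge 0$, this is a non-negative integer only when $a=2$.
\end{proof}

If $(a,b)=(1,0)$ then $\cC \simeq \cD$ by \cite[Theorem~A]{SS}. We assume from now on that $(a,b)=(2,1)$, so that $d=-1$. The pair $(\cL,Y)$ also satisfies these hypotheses, by Theorem~\ref{thm:A}.

\subsection{Two trivalent vertices}

The unit occurs in $\Sym^2 X$, so we may fix a symmetric self-duality of $X$. We use it to contract legs of tensors. Put $U=\Gamma(X^{\otimes 3})$. This space is two dimensional, and $\fS_3$ acts trivially on it since $X$ does not occur in $\lw^2 X$.

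Contracting two legs of an element of $U$ gives zero, since $\Gamma(X)=0$. For $u,v \in U$, contracting two legs of $u$ with two legs of $v$ gives a \emph{bubble}, which equals $B(u,v) \id_X$ for a scalar $B(u,v)$. The form $B$ is symmetric, as one sees by taking the trace, and it is non-degenerate by semi-simplicity. Let $H_{12|34}(u,v) \in \Gamma(X^{\otimes 4})$ be obtained by contracting one leg of $u$ with one leg of $v$, where $u$ carries the legs $1,2$ and $v$ carries the legs $3,4$. Let $P_{12|34}=\cv \otimes \cv$. We use similar notation for the other pairings of the legs.

\begin{lemma} \label{lem:rel}
There is a basis $c_1,c_2$ of $U$ with $B(c_1,c_1)=B(c_2,c_2)=0$ and $B(c_1,c_2)=-1$, such that the following three tensors are $\fS_4$-invariant:
\[
H_{12|34}(c_1,c_1), \qquad H_{12|34}(c_2,c_2), \qquad H_{12|34}(c_1,c_2)+H_{12|34}(c_2,c_1)+P_{12|34}.
\]
\end{lemma}

\begin{proof}
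The tensors in $\Gamma(X^{\otimes 4})$ that are antisymmetric under both $(1\,2)$ and $(3\,4)$ form a copy of $\End(\lw^2 X)$. This is a line, spanned by $P_{13|24}-P_{14|23}$. It contains $H_{13|24}(u,u)-H_{14|23}(u,u)$ for every $u$. Hence there is a quadratic form $q$ on $U$ such that
\[
H_{13|24}(u,u)+q(u)P_{13|24}=H_{14|23}(u,u)+q(u)P_{14|23}.
\]
Permuting the legs, we see that $H_{12|34}(u,u)+q(u)P_{12|34}$ equals this tensor too, and is $\fS_4$-invariant. Contract the legs $1$ and $2$ in the expressions for $12|34$ and $13|24$. We get $d\,q(u)=B(u,u)+q(u)$, and so $B(u,u)=-2q(u)$. Thus $q$ is non-degenerate. Choose a basis with $q(sc_1+tc_2)=st$, and extract the coefficients of $s^2$, $t^2$, and $st$.
\end{proof}

Fix such bases for both $X$ and $Y$. A \emph{diagram} with $n$ legs is a trivalent graph with $n$ numbered free ends and with each vertex labeled $1$ or $2$. We allow circles and strands that have no vertices. A diagram defines an element of $\Gamma(X^{\otimes n})$ and an element of $\Gamma(Y^{\otimes n})$. Diagrams span the latter space, by Proposition~\ref{prop:gen}.

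\begin{lemma} \label{lem:eval}
A diagram with no legs has the same value in $\cC$ and in $\cL$.
\end{lemma}

\begin{proof}
We evaluate the diagram using only relations that hold in both categories. We use induction on the number of vertices, and then on the length $\ell$ of a shortest cycle. A circle has value $-1$. A diagram with vertices contains a cycle. If $\ell=1$ the value is zero, and if $\ell=2$ we remove a bubble.

Suppose $\ell \ge 3$, and choose an edge of a shortest cycle. Number the four adjacent half-edges so that this edge forms $H_{12|34}$ and the cycle passes through $1$ and $3$. Replacing $H_{12|34}$ by $H_{13|24}$ shortens the cycle. If the two ends of the edge have the same label, Lemma~\ref{lem:rel} permits this replacement. If they have different labels, the third relation shows that exchanging the two labels changes the sign of the value, up to diagrams that have a shorter cycle or fewer vertices. After at most one such exchange, the cycle has two adjacent vertices with the same label.
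\end{proof}

\begin{lemma} \label{lem:transfer}
We have $\dim \Gamma(X^{\otimes n}) \ge D_n$. If equality holds then there is an isomorphism $\Gamma(Y^{\otimes n}) \to \Gamma(X^{\otimes n})$ that matches the two values of each diagram.
\end{lemma}

\begin{proof}
Suppose a linear combination of diagrams vanishes in $\cC$. By Lemma~\ref{lem:eval}, its value in $\cL$ pairs to zero with every diagram. Since $\cL$ is semi-simple, the pairing on $\Gamma(Y^{\otimes n})$ is non-degenerate, and so this value is zero. Thus the span of the diagrams in $\Gamma(X^{\otimes n})$ surjects onto $\Gamma(Y^{\otimes n})$, which has dimension $D_n$.
\end{proof}

\subsection{Tensor powers}

It remains to compute $\dim \Gamma(X^{\otimes n})$. Let $\delta \colon X \to X^{\otimes 2}$ be given by $c_1$, and let $\mu \colon X^{\otimes 2} \to X$ be given by $c_2$. Let $\delta'$ and $\mu'$ be the analogous maps given by $c_2$ and $c_1$. By Lemma~\ref{lem:rel}, $\mu$ is commutative and associative, $\delta$ is cocommutative and coassociative, and $\mu\delta=-\id$.

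On $X^{\otimes n}$, let $h_{ij}$ be the endomorphism that splits a strand off strand $i$ using $\delta$, and merges it into strand $j$ using $\mu$. Thus $h_{12}=(\id \otimes \mu)(\delta \otimes \id)$ when $n=2$. Put $\gamma_{ij}=1+h_{ij}$.

\begin{lemma} \label{lem:order}
For distinct $i$, $j$, and $l$, we have the following.
\begin{enumerate}[(a)]
\item The endomorphism $\gamma_{ij}+\gamma_{ji}-1$ factors through a sum of smaller tensor powers of $X$.
\item We have $\gamma_{ij}^2=\gamma_{ij}$ and $\gamma_{ji}\gamma_{ij}=0$.
\item The endomorphisms $\gamma_{ij}$ and $\gamma_{il}$ commute.
\item We have $\gamma_{jl} h_{il} \gamma_{ij}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b) we may take $n=2$. Put $h=h_{12}$ and $\beta=1+h_{12}+h_{21}$. The third relation of Lemma~\ref{lem:rel} gives
\[
\beta=\delta\mu+\delta'\mu'+\cv \circ \ev,
\]
which proves (a).

By associativity and coassociativity, $h^2$ is $h$ with a bubble $\mu\delta$ on its middle edge. So $h^2=-h$, and $\gamma_{12}$ is idempotent. Each of $\mu h$ and $\mu' h$ is a triangle with two equal labels, and Lemma~\ref{lem:rel} turns it into a vertex with a bubble $B(c_1,c_2)$ attached. The diagram $\ev \circ h$ is itself such a bubble. Hence $\mu h=-\mu$, $\mu'h=-\mu'$, and $\ev \circ h=-\ev$. It follows that $\beta(1+h)=0$, and so $\gamma_{21}\gamma_{12}=(\beta-h)(1+h)=0$. This proves (b).

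Statement (c) holds because $\delta$ is coassociative and cocommutative.

For (d), split an auxiliary strand $t$ off strand $i$, apply $(1+h_{jt})(1+h_{tj})=0$, and merge $t$ into strand $l$. By associativity and coassociativity, the four resulting terms are $h_{il}$, $h_{il}h_{ij}$, $h_{jl}h_{il}$, and $h_{jl}h_{il}h_{ij}$. Their sum is $\gamma_{jl}h_{il}\gamma_{ij}$.
\end{proof}

\begin{lemma} \label{lem:powers}
The objects $\lw^n X$ are pairwise non-isomorphic, and $X^{\otimes n}$ is the sum of $n!$ copies of $\lw^n X$ and copies of the $\lw^m X$ with $m<n$.
\end{lemma}

\begin{proof}
Work in the quotient of $\cC$, as an additive category, in which the simple constituents of the $X^{\otimes m}$ with $m<n$ are killed. There $\gamma_{ji}=1-\gamma_{ij}=-h_{ij}$, by Lemma~\ref{lem:order}(a). Together with (b) and (c), this shows that all the $\gamma_{ij}$ are commuting idempotents. By (d), we have $\gamma_{ij}\gamma_{jl}\gamma_{li}=0$.

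Expand $1=\prod_{i<j}(\gamma_{ij}+\gamma_{ji})$. We obtain orthogonal idempotents indexed by the tournaments on $n$ vertices, and those whose tournament contains a 3-cycle vanish. The remaining ones are indexed by total orders, which $\fS_n$ permutes simply transitively. Thus $X^{\otimes n} \cong k[\fS_n] \otimes M$ in the quotient, equivariantly, for some object $M$. Taking the sign component gives $M \cong \lw^n X$.

Suppose that $\lw^n X$ occurs in a smaller tensor power, for some $n$. Then so does every constituent of $X^{\otimes n}$, and only finitely many simples occur in all the powers of $X$. The length of $X^{\otimes m}$ then grows at most exponentially in $m$, contradicting Lemma~\ref{lem:transfer}. So $\lw^n X$ occurs in no smaller power, and the result follows by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Lemmas~\ref{lem:powers} and~\ref{lem:fusion}, the exterior powers of $X$ obey the fusion rule of Theorem~\ref{thm:A}(b). Hence $\dim \Gamma(X^{\otimes n})=D_n$ for all $n$. The isomorphisms of Lemma~\ref{lem:transfer} match diagrams, so they are compatible with permutations, tensor products, and contractions. They therefore define a fully faithful tensor functor $\cL \to \cC$ taking $Y$ to $X$. It is an equivalence since $X$ generates $\cC$.
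\end{proof}

\section{Ordered oligomorphic groups} \label{s:order}

In this section we prove Theorem~\ref{thm:D}. We briefly recall the setting from \cite{HS1}. A $G$-set is a finite union of quotients of orbits on powers of $\Omega$. A measure assigns a value $\mu(f)$ to each map $f$ of $G$-sets with transitive target. One thinks of $\mu(f)$ as the size of a fiber, and it is the actual size when the fibers are finite. It is additive in the source, multiplicative under composition, and invariant under base change. The measure is \emph{regular} if it is non-zero on all maps of transitive $G$-sets.

The category $\uPerm(G,\mu)$ has an object $\sC(X)$ for each $G$-set $X$. Morphisms $\sC(X) \to \sC(X')$ are the $G$-invariant functions on $X' \times X$, and they are composed by integrating against $\mu$. Throughout, $p$ is a prime, $C_p$ is the cyclic group of order $p$, and $\sigma$ is a generator of $C_p$, acting on $p$th powers by cyclic shift.

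\subsection{Values of the measure}

\begin{proof}[Proof that {\rm (a)} implies {\rm (b)}]
Let $f \colon Z \to X$ be a map of transitive $G$-sets, and suppose that $Z$ has an invariant total order. Put $t=\mu(f)$. Let $Z^{(n)}$ be the set of increasing $n$-tuples in $Z$ that lie in a single fiber of $f$. The map $Z^{(n)} \to X$ has measure $\binom{t}{n}$. Let $s$ and $s'$ be the measures of the two projections $Z^{(2)} \to Z$. Since $Z^{(3)}=Z^{(2)} \times_Z Z^{(2)}$, we have
\[
ts=ts'=\binom{t}{2}, \qquad tss'=\binom{t}{3}.
\]
As $t \ne 0$, this gives $3(t-1)^2=2(t-1)(t-2)$, and so $t=\pm 1$.

Every transitive $G$-set $X$ is a quotient of an orbit $Z$ on some $\Omega^n$, and $Z$ carries the lexicographic order. Thus $\mu(Z)$ and $\mu(Z \to X)$ are both $\pm 1$, and hence so is $\mu(X)$.
\end{proof}

\begin{proof}[Proof that {\rm (c)} implies {\rm (b)}]
Let $X$ be transitive, and put $t=\mu(X)$. The coefficient of $\bone$ in $\psi^p[\sC(X)]$ is the trace of $\sigma$ on $\Gamma(\sC(X^p))$, which is the number of $G$-orbits on $X^p$ that are stable under $\sigma$. By (c) this number is $1$, so $C_p$ freely permutes the orbits other than the diagonal. Each orbit maps onto $X$, so its measure lies in $t\bZ$. Hence $t^p-t \in pt\bZ$. Since $t \ne 0$, it follows that $p \nmid t$. This holds for every $p$, and so $t=\pm 1$.
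\end{proof}

\subsection{Splitting over the integers}

We now assume (b). Every map of transitive $G$-sets then has measure $\pm 1$, and so $\uPerm(G,\mu)$ is defined over $\bZ$.

\begin{lemma} \label{lem:free}
For any $G$-set $X$, the group $C_p$ freely permutes the $G$-orbits on the complement of the diagonal in $X^p$.
\end{lemma}

\begin{proof}
If such an orbit $O$ were stable under $C_p$, then $O \to O/C_p$ would be a map of transitive $G$-sets of measure $p$.
\end{proof}

\begin{proposition} \label{prop:split}
Let $A$ be the endomorphism ring of $\sC(X)$ over $\bZ$. Then $A$ is a product of matrix rings over $\bZ$, and each of its primitive idempotents has trace $\pm 1$.
\end{proposition}

\begin{proof}
The indicator functions $1_R$ of the orbits $R$ on $X \times X$ form a basis of $A$. The trace $\tr(1_R 1_{R'})$ is $\mu(R)=\pm 1$ if $R'$ is the transpose of $R$, and is zero otherwise. The trace pairing on $A$ is thus unimodular. For $f \in A \otimes \overline{\bF}_p$, Lemma~\ref{lem:free} gives
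\[
\tr(f^p)=\int_{X^p} f(x_1,x_2) f(x_2,x_3) \cdots f(x_p,x_1)=\int_X f(x,x)^p=\tr(f)^p.
\]
Nilpotent elements therefore have trace zero. So the radical of $A \otimes \overline{\bF}_p$ lies in the kernel of the trace pairing, and hence vanishes.

This holds for every $p$, so $A$ is a separable $\bZ$-algebra. It is thus an Azumaya algebra over its center, and the center is finite \'etale over $\bZ$ \cite[Ch.~II]{DI}. By Minkowski's theorem, the center is a product of copies of $\bZ$. Since the Brauer group of $\bZ$ is trivial, $A$ is a product of matrix rings.

On each factor, $\tr$ is the matrix trace multiplied by $\tr(e)$, where $e$ is a primitive idempotent of that factor. Unimodularity forces $\tr(e)=\pm 1$.
\end{proof}

In particular, $\cC$ is semi-simple. Each of its simple objects is the image of an idempotent defined over $\bZ$, and has dimension $\pm 1$.

\subsection{Adams operations}

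\begin{proof}[Proof that {\rm (b)} implies {\rm (c)}]
Let $L$ and $M$ be simple objects, defined over $\bZ$, with $L$ the image of an idempotent $e$ on $\sC(X)$. We take all $\Hom$ groups over $\bZ$. The coefficient of $[M]$ in $\psi^p[L]$ is the trace of $\sigma$ on $N'=\Hom(M,L^{\otimes p})$. We must show that this trace is the rank of $\Hom(M,L)$.

Put $N=\Hom(M,\sC(X^p))$. By Lemma~\ref{lem:free}, we have $N=N_0 \oplus N_1$ as a $C_p$-module. Here $N_0=\Hom(M,\sC(X))$ comes from the diagonal and has trivial action, while $N_1$ is a free $\bZ[C_p]$-module. The module $N'=e^{\otimes p}N$ is a direct summand of $N$. By the Krull--Schmidt theorem for $\bZ_p[C_p]$, the module $N' \otimes \bZ_p$ is the sum of a free module and $r$ copies of the trivial module, for some $r$. The trace of $\sigma$ on $N'$ is therefore $r$, which is also the dimension of the Tate cohomology group $\hat{H}^0(C_p,N')$.

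This group is the image of $e^{\otimes p}$ on $\hat{H}^0(C_p,N)=N_0/pN_0$. The map $e^{\otimes p}$ acts there through its diagonal block, which is the function $e(x,y)^p$ on $X \times X$. This function is congruent to $e(x,y)$ modulo $p$. Hence $r$ is the rank of $eN_0=\Hom(M,L)$. We conclude that $\psi^p[L]=[L]$, which completes the proof of Theorem~\ref{thm:D}.
\end{proof}

\end{document}
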